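\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[The aspherical Audin conjecture]{The Maslov class of displaceable aspherical Lagrangians and local coefficients in Floer theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Audin's conjecture for every closed aspherical Lagrangian that is displaceable in a tame symplectic manifold: its minimal Maslov number is $1$ or $2$. We assume neither monotonicity, nor a spin structure, nor orientability, and we put no condition on holomorphic spheres. The proof turns a displacement of $L$ into a path of almost complex structures for $L\times S^1$, and applies obstruction theory on the universal cover along this path. We also obtain holomorphic discs through every point, a restriction on the fundamental group, and a sharp restriction on the Maslov class of any displaceable Lagrangian with spin universal cover.
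\end{abstract}

\maketitle

\section{Introduction and main results}\label{S:intro}

Throughout, $(M,\omega)$ is a connected tame symplectic manifold of dimension $2n$, for instance $\R^{2n}$ or any closed one, and $L\subset M$ is a closed connected Lagrangian submanifold. We write $\mu$ for the Maslov class, $N_L\geq 0$ for the generator of $\mu(\pi_2(M,L))$, and $e(L)$ for the displacement energy. These notions are recalled in Section~\ref{S:basic}.

Fix any compatible, geometrically bounded almost complex structure $J$. We call a class in $H_2(M,L)$ \emph{effective} if it is a non-empty sum of classes of non-constant stable $J$-holomorphic discs. Such a class has positive area and comes from $\pi_2(M,L)$.

\begin{thm}\label{T:Audin}
If $L$ is aspherical and displaceable, then there is an effective class $\alpha$ with
$$\mu(\alpha)\in\{1,2\},\qquad \omega(\alpha)\leq e(L).$$
In particular, a closed aspherical Lagrangian in $\R^{2n}$ has $N_L=2$ if it is orientable, and $N_L=1$ if it is not.
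\end{thm}

The area bound is attained by the monotone product tori in $\R^{2n}$. The theorem shows, for example, that a Lagrangian torus with vanishing Maslov class in a closed symplectic manifold is never displaceable, even if its Floer cohomology is obstructed.

\begin{thm}\label{T:discs}
Let $L$ be aspherical, orientable and displaceable.
\begin{enumerate}
\item[(a)] Every point of $L$ lies on the boundary of a stable $J$-holomorphic disc of area at most $e(L)$ and Maslov index at least $2$. If no effective class has negative index, the index can be taken equal to $2$.
\item[(b)] Some effective class of index $2$ and area at most $e(L)$ is represented by a continuous disc whose boundary is a non-trivial element of $\pi_1(L)$ with centralizer of finite index.
\end{enumerate}
\end{thm}

Audin~\cite{Au} asked whether $N_L=2$ for all Lagrangian tori in $\R^{2n}$. After early work of Viterbo, Polterovich and Oh~\cite{Vi,Po1,Oh1}, the monotone case was settled by Buhovsky~\cite{Bu} and by Fukaya, Oh, Ohta and Ono~\cite{FOOO}. Buhovsky also found a disc of index $2$ through every point. Damian~\cite{Da} extended these results to monotone displaceable aspherical Lagrangians.

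Without monotonicity, Cieliebak and Mohnke~\cite{CM} treated tori in $\CC^n$ and $\CC P^n$. Fukaya~\cite{Fu1} outlined, and Irie~\cite{Ir} completed, a proof for oriented spin aspherical Lagrangians in $\CC^n$. The statement on centralizers originates in that work. Y.~Li~\cite{YL} extended it to Liouville domains with finite first Gutt--Hutchings capacity, where $L$ need not be displaceable. Recently S.~Li~\cite{SL1,SL2} studied the Maslov class and the fundamental group of oriented spin Lagrangians in $\CC^n$ by a Floer theory on based loops.

Theorems~\ref{T:Audin} and~\ref{T:discs} go beyond the theorem of Fukaya and Irie in two ways. The ambient manifold is arbitrary, and the spin hypothesis is removed, as is orientability in Theorem~\ref{T:Audin}. The second point matters already in $\R^{2n}$; see the remark at the end of Section~\ref{S:main}.

Theorem~\ref{T:Audin} is a special case of the following result.

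\begin{thm}\label{T:general}
Suppose that $L$ is displaceable and that its universal cover $\widetilde L$ is spin. Then there are an effective class $\alpha$ with $\omega(\alpha)\leq e(L)$ and an integer $j$ with $H_j(\widetilde L;\R)\neq0$ such that
$$\mu(\alpha)=2-j\qquad\text{or}\qquad\mu(\alpha)=j+1.$$
\end{thm}

For $S^1\times S^{n-1}\subset\R^{2n}$, $n\geq3$, this leaves the values $2$, $n$ and $3-n$. All three occur as the index of the generator of positive area: see~\cite{ALP}, \cite{Po2} for even $n$, and \cite{EEMS} for odd $n$, respectively. So neither alternative can be dropped. Theorem~\ref{T:general} also shows that every displaceable Lagrangian with $\pi_2(L)=0$ has non-zero Maslov class. For oriented spin Lagrangians in $\CC^n$ this is due to S.~Li~\cite{SL1}.

Buhovsky's argument uses only the cohomology ring of the torus. Over $\R$, this feature survives without monotonicity.

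\begin{thm}\label{T:cohtori}
Let $L$ be oriented, spin and displaceable, with $H^*(L;\R)\cong H^*(\TT^n;\R)$ as graded rings. Then there is an effective class of index $2$ and area at most $e(L)$, and the conclusion of Theorem~\ref{T:discs}(a) holds.
\end{thm}

In some manifolds displaceability is not needed.

\begin{cor}
Let $Y$ be a closed toric symplectic manifold, and allow $M$ to be a point. Every closed aspherical Lagrangian in $M\times Y$ bounds a disc of positive area and Maslov index $1$ or $2$.
\end{cor}

We never define the Floer cohomology of $L$. Instead we follow the disc $\{pt\}\times\Delta$ on the Lagrangian $L\times\partial\Delta$. If $\Delta$ has area greater than $e(L)$, a deformation of the almost complex structure makes this disc disappear. We show that it can disappear only with the help of the homology of $\widetilde L$, in the degrees listed in Theorem~\ref{T:general}.

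The deformation is Gromov's graph construction~\cite{Gr}, with an energy estimate as in~\cite{Ch,Oh2}. The use of the universal cover follows Damian, and is close in spirit to~\cite{SL1,SL2}. Obstruction theory and pseudo-isotopies come from~\cite{FOOO,Fu2}. Yuan~\cite{Yu} also finds discs of index $2$ through the invariance of disc counts, under a different hypothesis. Our analytic input is the system of Kuranishi structures on moduli spaces of discs from~\cite{FOOO-II,FOOO-K}, stated in Section~\ref{SS:operations}. When curves of negative index exist, we do not prove that the class in Theorem~\ref{T:Audin} has a connected holomorphic representative.

Section~\ref{S:main} deduces the results above from a list of properties of certain operations on differential forms. Section~\ref{S:constr} constructs these operations and states Theorems~\ref{T:path}, \ref{T:systems} and~\ref{T:operations}, which provide the properties. Those three theorems are proved in Section~\ref{S:proofs}. Section~\ref{S:basic} collects our conventions.

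\section{Proof of main results}\label{S:main}

Let $L$ be displaceable. By Gromov compactness we can fix $A>e(L)$ such that no effective class has area in $(e(L),A]$.

In Section~\ref{S:constr} we choose a two-torus $\Sigma$ with an area form, a disc $\Delta\subset\Sigma$ of area $A$, and a path $J_\lambda$, $\lambda\in[0,1]$, of compatible almost complex structures on the product $(X,\Omega)=M\times\Sigma$. Put
$$K=L\times\partial\Delta,\qquad\delta=[\{pt\}\times\Delta]\in H_2(X,K).$$
For $\beta\in H_2(X,K)$ let $w(\beta)$ be the winding number of $\partial\beta$ around $\partial\Delta$. Thus $w(\delta)=1$, $\Omega(\delta)=A$ and $\mu(\delta)=2$.

Let $G_\lambda\subset H_2(X,K)$ be the monoid generated by the classes of stable $J_\lambda$-discs, and let $G$ be the monoid generated by all the $G_\lambda$. Non-zero elements of $G$ have positive area, and only finitely many have area at most $A$. The path has the following properties.
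\begin{itemize}
\item[(G1)] We have $w\geq0$ on $G$. A stable $J_0$-disc with $w=0$ is a stable $J$-disc in a fibre $M\times\{z\}$.
\item[(G2)] The only class in $G_0$ with $w=1$ and area at most $A$ is $\delta$. There is no such class in $G_1$.
\end{itemize}

Let $\Lambda$ be the quotient of the monoid algebra $\R[G]$, with basis $T^\beta$, by the span of those $T^\beta$ with $\Omega(\beta)>A$ or $w(\beta)\geq2$. It is a finite dimensional algebra, placed in even parity. We write $x_\beta$ for the coefficient of $T^\beta$ in an expression $x$.

We use certain $\Z_2$-graded local systems $\cA$ of real algebras on $K$, called \emph{coefficient systems}. Let $C$ be the space of $\cA$-valued differential forms on $[0,1]\times K$. Let $r_i\colon C\to C_i$, $i=0,1$, be the restriction to forms on $\{i\}\times K$. Both restrictions are surjective quasi-isomorphisms, and the cohomology is $H^*(K;\cA)$. The word \emph{degree} always means the degree of a differential form. The \emph{parity} $|x|$ is the degree, plus the parity in $\cA$, plus one.

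For $\beta\in G$ of area at most $A$ there are odd operations $m_{k,\beta}\colon C^{\otimes k}\to C$ such that the following holds.
\begin{itemize}
\item[(A1)] The operation $m_{k,\beta}$ has degree $2-k-\mu(\beta)$. We have $m_{1,0}=d$, the operation $m_{2,0}$ is the product up to the usual sign, and the other $m_{k,0}$ vanish. The sums $m_k=\sum_\beta m_{k,\beta}T^\beta$ satisfy the curved $A_\infty$ relations on $C\otimes\Lambda$:
$$\sum(-1)^{|x_1|+\dots+|x_{i-1}|}\,m_{k'}(x_1,\dots,x_{i-1},m_{k''}(x_i,\dots),\dots,x_k)=0.$$
\item[(A2)] The map $r_i$ intertwines $m_{k,\beta}$ with an operation $m^i_{k,\beta}$ on $C_i$, which vanishes unless $\beta\in G_i$.
\item[(A3)] We have $m^0_{0,\delta}\neq0$.
\item[(A4)] Let a point of $K$ be given in advance. For $\beta\neq0$, all values of $m^0_{k,\beta}$ vanish at this point, unless it lies on the boundary of a stable $J_0$-disc of class $\beta$.
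\end{itemize}
The operations and relations are available for $k$ up to any prescribed bound. This suffices, since the maximal ideal of $\Lambda$ is nilpotent.

We need two coefficient systems. Put $\Gamma=\pi_1(K)=\pi_1(L)\times\Z$.
\begin{itemize}
\item[(C1)] If $\widetilde L$ is spin, there is a coefficient system with
$$H^j(K;\cA)\cong\Hom\big(H_j(\widetilde L;\R),\R[\Gamma]\big).$$
\item[(C2)] If $L$ is as in Theorem~\ref{T:cohtori}, there is a coefficient system with $H^j(K;\cA)=0$ for $j>0$.
\end{itemize}
The first system has three more properties, used only for Theorem~\ref{T:discs}(b). Let $P(\beta)\subset\Gamma$ be the set of elements that bound a continuous disc of class $\beta$.
\begin{itemize}
\item[(U1)] The flat sections of $\cA$ have a homogeneous basis $\be_g$, $g\in\Gamma$, with $m_{2,0}(\be_g,\be_h)=\pm\be_{hg}$. The section $\be=\be_1$ is the unit, so $m_{2,0}(\be,x)+(-1)^{|x|}m_{2,0}(x,\be)=0$.
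\item[(U2)] There are direct summands $\cA_\beta\subset\cA$ whose flat sections are spanned by the $\be_g$ with $g\in P(\beta)$. If each $x_i$ has values in $\cA_{\beta_i}$, then $m_{k,\beta}(x_1,\dots,x_k)$ has values in $\cA_{\beta+\beta_1+\dots+\beta_k}$.
\item[(U3)] If (A4) is not required, the operations can be chosen so that $m_{k,\beta}(\dots,\be,\dots)=0$ for all $\beta\neq0$.
\end{itemize}

We now derive two lemmas from these properties. List the non-zero classes of $G$ with $w=0$ and area at most $A$ as $\alpha_1,\dots,\alpha_N$, in order of non-decreasing area. By (G1) and the choice of $A$, each $\alpha_i$ that lies in $G_0$ projects to an effective class with the same Maslov index and with area at most $e(L)$.

Call $b=\sum_i b_{\alpha_i}T^{\alpha_i}\in C\otimes\Lambda$ \emph{admissible} if each $b_{\alpha_i}$ has even parity and degree $1-\mu(\alpha_i)$, and if $r_0b_{\alpha_i}=0$ whenever $\alpha_i\notin G_0$. For such $b$ put
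$$m(b)=\sum m_k(b,\dots,b),\qquad Dx=\sum m_k(b,\dots,b,x,b,\dots,b),$$
and define $m_2^b(x,y)$ in the same way, by inserting $b$ in all possible positions. Then $m(b)_0=0$, and $m(b)_\beta$ has degree $2-\mu(\beta)$. Also $D=d+\sum_{\gamma\neq0}D_\gamma T^\gamma$, where $D_\gamma$ has degree $1-\mu(\gamma)$. The $A_\infty$ relations give
\begin{gather}
D\,m(b)=0,\label{E:one}\\
D^2x+m_2^b(m(b),x)+(-1)^{|x|}m_2^b(x,m(b))=0.\label{E:two}
\end{gather}
In the lemmas, either $U=0$, or (U3) is in force and $U=\R\be$. In both cases every $u\in U\otimes\Lambda$ satisfies
\begin{equation}\label{E:unit}
Du=0,\qquad m_2^b(u,x)+(-1)^{|x|}m_2^b(x,u)=0.
\end{equation}

\begin{lem}\label{L:obstruction}
There is an admissible $b$ for which one of the following holds.
\begin{enumerate}
\item[(i)] $m(b)_{\alpha_i}\in U$ for all $i$.
\item[(ii)] For some $l$ with $\alpha_l\in G_0$, we have $m(b)_{\alpha_i}\in U$ for $i<l$, while the form $o=m(b)_{\alpha_l}$ is closed, not exact, and not in $U$.
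\end{enumerate}
\end{lem}

\begin{proof}
We start with $b=0$ and argue by induction on $l$. Suppose that $m(b)_{\alpha_i}\in U$ for $i<l$, and put $o=m(b)_{\alpha_l}$. If $\alpha_l$ is a sum of two non-zero elements of $G$, then both occur earlier in the list. So by~\eqref{E:unit}, the coefficient of $T^{\alpha_l}$ in~\eqref{E:one} reads $do=0$.

Adding $cT^{\alpha_l}$ to $b$ adds $dc$ to $o$, and leaves the earlier coefficients of $m(b)$ unchanged. If $o\in U$, take $c=0$. If $\alpha_l\notin G_0$, then $r_0o=0$ by (A2) and admissibility. Since $\ker r_0$ is acyclic, we can take $c\in\ker r_0$ with $dc=-o$. If $\alpha_l\in G_0$ and $o$ is exact, take any $c$ with $dc=-o$. In each case $c$ can be chosen with the required degree and parity, and the induction continues. The remaining case is (ii).
\end{proof}

\begin{lem}\label{L:killing}
In case (i), some $\alpha_i\in G_0$ satisfies $H^{\mu(\alpha_i)-1}(K;\cA)\neq0$.
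\end{lem}

\begin{proof}
Let $\Lambda'\subset\Lambda$ be spanned by the $T^\beta$ with $w(\beta)=1$. It is an ideal of square zero. We have $m(b)=u+q$ with $u\in U\otimes\Lambda$ and $q\in C\otimes\Lambda'$. By \eqref{E:one}--\eqref{E:unit}, the operator $D$ is a differential on $C\otimes\Lambda'$, and $Dq=0$.

By (A2), $D$ induces differentials $D^i$ on $C_i\otimes\Lambda'$. The filtration by area is finite and its graded differential is $d$, so the $r_i$ are quasi-isomorphisms for these differentials too. Every term of $q$ involves an operation $m_{k,\beta}$ with $w(\beta)=1$. Hence (G2) and (A2) give
$$r_1q=0,\qquad r_0q=m^0_{0,\delta}\,T^\delta.$$
No insertion of $b$ appears in the second formula, because $\delta$ already has area $A$. The first formula shows that $q$ is exact. Therefore
\begin{equation}\label{E:exact}
D^0y=m^0_{0,\delta}\,T^\delta
\end{equation}
for some $y\in C_0\otimes\Lambda'$. Discarding the other components, we may assume that $y_\beta$ has degree $1-\mu(\beta)$.

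Let $B$ be the set of $\beta\in G$ with $w(\beta)=1$ and $\delta-\beta\in G_0$. Order it by area, so that $\delta$ comes last. By (A2) and admissibility, $D^0_\gamma=0$ for $\gamma\notin G_0$. So for $\beta\in B$, the coefficient $(D^0y)_\beta$ is $dy_\beta$ plus terms involving only the $y_{\beta'}$ with $\beta'\in B$ of smaller area.

Suppose the lemma is false. We make $y_\beta$ vanish successively for $\beta\in B\setminus\{\delta\}$. If this has been done for the predecessors of $\beta$, then~\eqref{E:exact} gives $dy_\beta=0$. The class $\delta-\beta$ is one of the $\alpha_i\in G_0$, and $y_\beta$ has degree $\mu(\alpha_i)-1$. Hence $y_\beta=dv$. Subtracting $D^0(vT^\beta)$ from $y$ preserves~\eqref{E:exact} and removes $y_\beta$. Apart from that, it changes only coefficients of greater area.

At the end,~\eqref{E:exact} gives $m^0_{0,\delta}=dy_\delta$. But $y_\delta$ has degree $-1$, so it vanishes. This contradicts (A3).
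\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:Audin} and~\ref{T:general}]
Apply the lemmas to the system (C1), with $U=0$. In case (ii) we have $H^{2-\mu(\alpha_l)}(K;\cA)\neq0$ with $\alpha_l\in G_0$. In case (i) we have $H^{\mu(\alpha_i)-1}(K;\cA)\neq0$ with $\alpha_i\in G_0$. Projecting the class to $M$ and using (C1), we obtain Theorem~\ref{T:general}.

If $L$ is aspherical, then $\widetilde L$ is contractible. So it is spin, and $j=0$. This gives the first assertion of Theorem~\ref{T:Audin}. Now let $L\subset\R^{2n}$. Then $L$ is displaceable, and every loop in $L$ bounds a disc. The Maslov index of the disc is congruent modulo $2$ to the value of $w_1(L)$ on the loop. Thus $N_L$ is even exactly when $L$ is orientable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:discs}]
We use the system (C1). Its cohomology is concentrated in degree $0$, and $\mu$ is even on $G$. So Lemma~\ref{L:killing} excludes case (i). In case (ii) the form $o$ must have degree $0$. Hence $\mu(\alpha_l)=2$, and $o$ is a non-zero flat section.

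(a) Take $U=0$, and use (A4) at a point $(p,z)\in K$, where $p$ is the given point of $L$. The section $r_0o$ does not vanish at $(p,z)$. Hence neither does some term
$$m^0_{k,\gamma}(r_0b_{\gamma_1},\dots,r_0b_{\gamma_k}),\qquad\gamma+\gamma_1+\dots+\gamma_k=\alpha_l,\quad\gamma_i\in G_0.$$
Since $b_{\gamma_i}\neq0$, we have $1-\mu(\gamma_i)\geq0$, and so $\mu(\gamma_i)\leq0$. It follows that $\mu(\gamma)\geq2$, with equality if no effective class has negative index. By (A4), there is a stable $J_0$-disc of class $\gamma$ whose boundary contains $(p,z)$. By (G1) it is a stable $J$-disc in $M$. Its area is at most $A$, hence at most $e(L)$.

(b) Now use (U3) and take $U=\R\be$. In the proof of Lemma~\ref{L:obstruction}, we can arrange inductively that each $b_{\alpha_i}$ has values in $\cA_{\alpha_i}$. Indeed, the next obstruction then has values in the corresponding summand by (U2), and we project its primitive to that summand. We obtain
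$$o=\sum_{g\in S}c_g\be_g,\qquad c_g\neq0,$$
where $S\subset P(\alpha_l)$ is finite and contains an element $g\neq1$.

We claim that $S$ is invariant under conjugation. Let $h\in\Gamma$. Consider elements $x=\be_h+\sum_{i<l}x_{\alpha_i}T^{\alpha_i}$ of the same parity as $\be_h$, with $x_{\alpha_i}$ of degree $-\mu(\alpha_i)$. By~\eqref{E:two} and~\eqref{E:unit}, we have $(D^2x)_{\alpha_i}=0$ for $i<l$, and
\begin{equation}\label{E:central}
-(D^2x)_{\alpha_l}=m_{2,0}(o,\be_h)+(-1)^{|\be_h|}m_{2,0}(\be_h,o).
\end{equation}
We can choose the $x_{\alpha_i}$ successively so that $(Dx)_{\alpha_i}=0$ for $i<l$. Indeed, once the earlier coefficients vanish, $(Dx)_{\alpha_i}$ is closed. Its degree $1-\mu(\alpha_i)$ is odd, so it is exact.

The coefficient $(Dx)_{\alpha_l}$ vanishes as well, since it has degree $-1$. Hence~\eqref{E:central} is zero. By (U1) this implies $hS=Sh$, which proves the claim.

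Thus $g$ has a finite conjugacy class, and it bounds a disc of class $\alpha_l$. Since $w(\alpha_l)=0$, we have $g\in\pi_1(L)\times\{0\}$. The projection of this disc to $M$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cohtori}]
The first paragraph of the preceding proof and the proof of part (a) use only that $\mu$ is even and that $H^j(K;\cA)=0$ for $j>0$. So they apply to the system (C2).
\end{proof}

\begin{proof}[Proof of the Corollary]
Delzant's construction presents $Y$ as the quotient of a simply connected moment level $Z\subset\CC^r$ by a free torus action. Let $L\subset M\times Y$ be the given Lagrangian, and let $L'\subset M\times Z$ be its preimage. It is a torus bundle over $L$, hence aspherical. It is also a displaceable Lagrangian in $M\times\CC^r$.

By Theorem~\ref{T:Audin}, $L'$ bounds a disc of positive area and index $1$ or $2$. As $Z$ is simply connected, this disc is homotopic, relative to its boundary, to a disc in $M\times Z$. Projection to $M\times Y$ preserves the area. It also preserves the index, because the two bundle pairs differ by the trivial pair generated by the torus action.
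\end{proof}

\begin{rem}
There are orientable aspherical Lagrangians in $\R^{2n}$ that are not spin. Let $Q$ be the flat $\TT^3$-bundle over $\TT^2$ with monodromies $\mathrm{diag}(-1,-1,1)$ and $\mathrm{diag}(1,-1,-1)$. Then $TQ$ is the sum of a trivial plane bundle and three line bundles pulled back from $\TT^2$. Their classes are $a$, $a+a'$ and $a'$, where $a,a'$ is a basis of $H^1(\TT^2;\Z_2)$. So $w_1(Q)=0$ and $w_2(Q)=aa'$, which is non-zero because $Q\to\TT^2$ has a section. The bundle $TQ\otimes\CC$ is trivial. Hence $Q$ has a Lagrangian immersion in $\R^{10}$, and $Q\times S^1$ has a Lagrangian embedding in $\R^{12}$; see~\cite{ALP}.
\end{rem}

\section{The product Lagrangian, coefficient systems, and the disc operations}\label{S:constr}

\subsection{The path of almost complex structures}

Choose a compactly supported Hamiltonian $H$ with $\|H\|<A$ whose time-one map displaces $L$. We may assume that $\min H_t\leq0\leq\max H_t$, and that $H_t=0$ for $t$ near $0$ and $1$. There is $\kappa>0$ such that every path $\gamma\colon[0,1]\to M$ with ends on $L$ satisfies
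\begin{equation}\label{E:kappa}
\int_0^1|\dot\gamma-X_{H_t}(\gamma)|^2\,dt\geq\kappa.
\end{equation}
Otherwise, since the metric is complete, the Arzel\`a--Ascoli theorem would produce a Hamiltonian chord from $L$ to $L$.

Fix $R>A/(2\kappa)$. Let $\rho\colon\R\to[0,1]$ be a smooth function supported in $(-R-1,R+1)$, equal to $1$ on $[-R,R]$, and monotone on either side of this interval. Use coordinates $s+it$ on $\CC$. Let $\Delta\subset\R\times[0,1]$ be a compact convex domain with smooth boundary that contains $[-R-1,R+1]\times[0,1]$. Let $\Sigma$ be the quotient of $\CC$ by a lattice so sparse that $\Delta$ embeds.

The continuous function $\max_{x\in M}\rho'(s)H_t(x)$, extended by zero to $\Sigma$, is non-negative and has integral $\|H\|$. So there is a strictly larger smooth function $f$ on $\Sigma$ with $\int_\Delta f\,ds\wedge dt=A$. On $X=M\times\Sigma$ put
$$\Omega=\omega+f\,ds\wedge dt,\qquad\Omega_\lambda=\Omega-\lambda\,d(\rho H\,dt).$$
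The $\Omega_\lambda$-orthogonal complement of $TM$ is spanned by $\partial_s$ and $\partial_t+\lambda\rho X_H$, and
$$\Omega_\lambda(\partial_s,\partial_t+\lambda\rho X_H)=f-\lambda\rho'H>0.$$
Hence $\Omega_\lambda$ is symplectic. Let $\widehat J_\lambda$ equal $J$ on $TM$ and send $\partial_s$ to $\partial_t+\lambda\rho X_H$. This structure is compatible with $\Omega_\lambda$, and it makes the projection to $\Sigma$ holomorphic.

The form $\rho H\,dt$ has compact support disjoint from $M\times\partial\Delta$. Moser's argument gives an isotopy $\psi_\lambda$, supported in the same set, with $\psi_0=\mathrm{id}$ and $\psi_\lambda^*\Omega_\lambda=\Omega$. We define $J_\lambda=\psi_\lambda^*\widehat J_\lambda$. Outside a compact set this is the product structure.

\begin{thm}\label{T:path}
The path $J_\lambda$ satisfies (G1) and (G2). The stable $J_0$-discs of class $\delta$ with one boundary marked point are smooth and regular, and evaluation identifies their moduli space with $K$.
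\end{thm}

\subsection{Coefficient systems}

For a real vector space $V$, let $|V|$ be its orientation line, placed in parity $\dim V$. Graded lines and forms are always permuted according to the Koszul rule.

Let $c=(E,F)$ be a complex vector bundle with a totally real boundary condition, over a possibly nodal disc with a boundary marked point $z_0$. Let $\bar\partial_c$ be a Cauchy--Riemann operator on it, and put
$$\fo(c)=|\ker\bar\partial_c|\otimes|\operatorname{coker}\bar\partial_c|^{-1}\otimes|F_{z_0}|^{-1}.$$
If the point $z_0$ of $c''$ is attached to a boundary point of $c'$, linear gluing gives an isomorphism
\begin{equation}\label{E:glue}
\fo(c'\#c'')\cong\fo(c')\otimes\fo(c'').
\end{equation}
These isomorphisms are associative, and gluings at different points commute; see \cite[Chapter~8]{FOOO} and \cite[Section~11]{Se}. For a map $u$ of a marked nodal disc to $(X,K)$, we write $\fo(u)=\fo(u^*TX,u^*TK)$.

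A \emph{coefficient system} is a local system $\cA$ of $\Z_2$-graded real vector spaces on $K$, of any rank, together with even linear maps
$$\Phi_u\colon\cA_{u(z_1)}\otimes\dots\otimes\cA_{u(z_k)}\longrightarrow\fo(u)\otimes\cA_{u(z_0)}.$$
Here $u$ runs over all maps of nodal discs to $(X,K)$, with boundary marked points $z_0,\dots,z_k$ in counterclockwise order, $k\geq0$. We require the following.
\begin{itemize}
\item The map $\Phi_u$ is invariant under reparametrization. It is locally constant under deformations of $u$, including the smoothing of nodes.
\item If $u$ is obtained by attaching the point $z_0$ of $u''$ to the point $z_i$ of $u'$, then under~\eqref{E:glue} the map $\Phi_u$ is $\Phi_{u'}$ with $\Phi_{u''}$ inserted as its $i$-th argument.
\item If $k=0$, then $\Phi_u\neq0$.
\end{itemize}
Constant discs with $k=2$ make $\cA$ a local system of associative algebras. Local systems of algebras are also used to handle non-orientability in~\cite{KS}.

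By an $\cA$-valued form we mean one that is locally a finite sum of ordinary forms times flat sections. These forms give a fine resolution of $\cA$, so they compute cohomology with local coefficients.

\begin{thm}\label{T:systems}
Coefficient systems as in (C1) and (C2) exist.
\end{thm}

\subsection{The operations}\label{SS:operations}

Let $\cM_{k+1}(\beta)$ be the space of pairs $(\lambda,u)$, where $u$ is a stable $J_\lambda$-disc of class $\beta$ with $k+1$ cyclically ordered boundary marked points. Put $\ev_i(\lambda,u)=(\lambda,u(z_i))\in[0,1]\times K$. We use the following results of Fukaya, Oh, Ohta and Ono. They concern a closed Lagrangian in a tame symplectic manifold and a smooth path of tame almost complex structures.

\begin{itemize}
\item[(K1)] \cite[Theorem~2.16]{FOOO-II}. The compact spaces $\cM_{k+1}(\beta)$ carry Kuranishi structures with corners, for which $\ev_0$ is weakly submersive of relative dimension $\mu(\beta)+k-2$. The boundary consists of the faces $\lambda=0,1$ and the fibre products
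$$\cM_{k'+1}(\beta')\;{}_{\ev_i}\!\times_{\ev_0}\cM_{k''+1}(\beta''),$$
where $k'+k''=k+1$, $\beta'+\beta''=\beta$ and $1\leq i\leq k'$. These identifications are compatible at corners. The space $\cM_{k+1}(0)$ is empty for $k\leq1$. For $k\geq2$ it is the product of $[0,1]\times K$ with the moduli space of marked discs.
\item[(K2)] \cite[Chapter~22, proof of Theorem~21.35]{FOOO-K}. For $k$ and $\Omega(\beta)$ below given bounds, and after adding collars, there are arbitrarily small continuous families of perturbations (CF-perturbations) compatible with these identifications. For them $\ev_0$ is a submersion on the perturbed zero sets. The constant discs are left unperturbed.
\item[(K3)] \cite[Chapters~7--10 and~22]{FOOO-K}. The resulting integration along the fibres $(\ev_0)_!$ satisfies Stokes' formula and commutes with restriction to $\lambda=0,1$. On the fibre products above it equals the iterated integral.
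\end{itemize}

These references assume that the Lagrangian is relatively spin, and add the assertion that the spaces are oriented. The hypothesis serves only for that assertion: orientations play no part in the construction of the charts or the perturbations. The integral in (K3) is defined, and its formulas are proved, chart by chart with a partition of unity. So (K3) applies to forms twisted by the relative orientation line $|T_{\ev_0}|$. We use (K1)--(K3) in this twisted form, and keep track of the orientation lines ourselves.

Let $\tau$ be the orientation line of the boundary of the disc; it is odd. Let $\fa$ be the two-dimensional Lie algebra of automorphisms of the disc that fix $z_0$. The virtual tangent space of the moduli space at fixed $\lambda$ is the index of $\bar\partial_u$, plus the motions of $z_1,\dots,z_k$, minus $\fa$. Hence
\begin{equation}\label{E:or}
|T_{\ev_0}|\cong\fo(u)\otimes\tau^{\otimes k}\otimes|\fa|^{-1}.
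\end{equation}
This isomorphism is defined where the domain is smooth. It extends uniquely over each chart, since the nodal locus consists of boundary faces and strata of codimension at least two.

We realize the parity shift in $C$ by using forms with values in $\tau\otimes\cA$, and we fix an odd isomorphism $\iota\colon|\fa|\to\tau$ taking orientations to orientations. The maps $\Phi_u$ are locally constant on the moduli space, so they extend uniquely to small charts. Put $m_{1,0}=d$, and for all other $(k,\beta)$ put
\begin{equation}\label{E:def}
m_{k,\beta}(x_1,\dots,x_k)=\iota\,(\ev_0)_!\,\Phi\big(\ev_1^*x_1\wedge\dots\wedge\ev_k^*x_k\big).
\end{equation}
By~\eqref{E:or}, the integrand has values in $|T_{\ev_0}|\otimes|\fa|\otimes\ev_0^*\cA$, so the formula makes sense. On a compact part of a chart only finitely many flat sections of $\cA$ occur. Thus~\eqref{E:def} is locally a finite sum of ordinary fibre integrals, and its value lies in $C$.

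\begin{thm}\label{T:operations}
For a suitable sign of $\iota$ and sufficiently small perturbations, these operations satisfy (A1)--(A4). For the system (C1), properties (U1)--(U3) hold as well.
\end{thm}

\section{Existence and properties of the operations -- proofs}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:path}]
The isotopy $\psi_\lambda$ fixes $K$, so we may work with $\widehat J_\lambda$ and $\Omega_\lambda$. A holomorphic sphere has constant projection to $\Sigma$. The projection of a holomorphic disc lifts to $\CC$. By the argument principle, it is either constant or a branched cover of $\Delta$ of degree $w\geq1$. This proves (G1).

It also shows that a class in $G_\lambda$ with $w=1$ is the class of one holomorphic section over $\Delta$, plus classes of holomorphic curves in fibres. Such a section is the graph of a map $v\colon(\Delta,\partial\Delta)\to(M,L)$ with $J\partial_sv=\partial_tv-\lambda\rho X_H$. Its area is
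$$\int_\Delta\big(f-\lambda\rho'H+|\partial_tv-\lambda\rho X_H|^2\big)\,ds\wedge dt.$$
For $\lambda=1$, apply~\eqref{E:kappa} to the paths $v(s,\cdot)$ with $|s|\leq R$. The area is then at least $2R\kappa>A$. For $\lambda=0$ the area is at least $A$, with equality only if $v$ is constant. This proves (G2).

In particular, the stable $J_0$-discs of class $\delta$ with one marked point are the discs $\{p\}\times\Delta$, $p\in L$, marked at a point of $\partial\Delta$. Their bundle pair is the sum of a trivial pair and a line bundle pair of index $2$. So they are regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:systems}]
We use the orientation operators familiar from Floer theory \cite[Chapter~8]{FOOO}, \cite[Section~11]{Se}. Let $\widehat K\to K$ be a covering with a spin structure, and let $p,q\in\widehat K$ lie over the same point $x$. A \emph{cap} from $p$ to $q$ consists of the following data:
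\begin{itemize}
\item a bundle pair $(E,F)$ over the disc, with an identification $F_{z_0}\cong T_xK$;
\item an orientation and a spin structure on $F$ over the boundary cut open at $z_0$, identified with those of $T_p\widehat K$ at the start and with those of $T_q\widehat K$ at the end.
\end{itemize}
Adding a trivial pair $(\CC,\R)$ to all bundles changes none of the lines $\fo$. So we may assume that the rank $r$ is at least $3$.

We claim that the lines $\fo(c)$ of all caps from $p$ to $q$ are canonically identified. After trivializing $E$, a cap is a path with fixed ends in the homotopy quotient of $U(r)$ by $\Spin(r)$. This space fibres over the $3$-connected space $B\Spin(r)$ with fibre $U(r)$. So it is connected, with $\pi_1=\Z$ and $\pi_2=0$. Therefore each component of the space of caps is simply connected, and $\fo(c)$ is canonically constant on it.

One passes from a component to the next by gluing in, at an interior point, a sphere carrying a bundle of degree one. This changes the index by a complex virtual vector space, whose orientation identifies the two lines. The choices involved form a connected space, so the identification does not depend on them. It commutes with~\eqref{E:glue}. This proves the claim. We denote the resulting graded line by $\Theta(p,q)$. It is locally constant in $(p,q)$.

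\smallskip
\emph{The system (C1).} Take $\widehat K=\widetilde K=\widetilde L\times\R$, and put
$$\cA_x=\prod_p\bigoplus_q\Theta(p,q)^{-1},$$
where $p$ and $q$ run over the points above $x$. Its elements are matrices with finitely many non-zero entries in each row.

Given $u$, choose lifts $a_0,\dots,a_k$ to $\widetilde K$ of its boundary arcs, where the $i$-th arc starts at $z_i$. For $i\geq1$, let $p_i$ be the end of $a_{i-1}$ and let $q_i$ be the start of $a_i$. Let $p_0$ be the start of $a_0$ and let $q_0$ be the end of $a_k$. Attach a cap from $p_i$ to $q_i$ at each $z_i$, $i\geq1$. This turns the bundle pair of $u$ into a cap from $p_0$ to $q_0$. So~\eqref{E:glue} gives $\Theta(p_0,q_0)\cong\fo(u)\otimes\bigotimes_{i\geq1}\Theta(p_i,q_i)$. Its transpose is an isomorphism
$$\bigotimes_{i\geq1}\Theta(p_i,q_i)^{-1}\cong\fo(u)\otimes\Theta(p_0,q_0)^{-1}.$$

Define $\Phi_u$ by applying this isomorphism to matrix entries and summing over all lifts. For fixed $p_0$ only finitely many lifts contribute, by finiteness of the rows. The construction is invariant under reparametrization and locally constant. The composition rule is the associativity of~\eqref{E:glue}. For $k=0$, each row of $\Phi_u$ has exactly one non-zero entry. Thus $\cA$ is a coefficient system.

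For $g\in\Gamma$, the set of pairs $(p,gp)$ is a copy of the simply connected space $\widetilde K$. Hence $\Theta^{-1}$ has a flat generator $\be_g$ on it, given by an orientation. These generators identify $\cA$ with the direct image of the constant system $\R[\Gamma]$ on $\widetilde K$. Shapiro's lemma gives
$$H^j(K;\cA)\cong H^j(\widetilde K;\R[\Gamma])\cong\Hom\big(H_j(\widetilde L;\R),\R[\Gamma]\big).$$

\smallskip
\emph{The system (C2).} Take $\widehat K=K$. Every $u$ is now itself a cap. So $\fo(u)$ is identified with the line $\R$ of the trivial cap, compatibly with gluing. For any non-zero local system $V$ we therefore get a coefficient system $\cA=\End V$. The map $\Phi_u$ composes its arguments with the parallel transports along the boundary arcs, in the order in which they are met.

Choose a map $K\to\TT^{n+1}$ that induces an isomorphism on $H^1(\,\cdot\,;\Z)$. By the hypothesis on the cohomology ring, it induces an isomorphism on real cohomology. Let $V$ be the space of polynomials on $\R^{n+1}$, with $\Z^{n+1}$ acting by translations, and let $V_i$ consist of those of degree at most $i$. We regard these as local systems on both $\TT^{n+1}$ and $K$.

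The quotients $V_i/V_{i-1}$ are constant, so $H^*(K;V_i)\cong H^*(\TT^{n+1};V_i)$. By compactness the same holds for the union $V$. The group $H^*(\TT^{n+1};V)$ is computed by a tensor power of the two-term complex
$$\R[\xi]\to\R[\xi],\qquad\phi(\xi)\mapsto\phi(\xi+1)-\phi(\xi),$$
whose differential is onto. Hence $H^j(K;V)=0$ for $j>0$.

The restriction $\Hom(V_i,V)\to\Hom(V_{i-1},V)$ is onto, and its kernel is a finite sum of copies of $V$. By induction the systems $\Hom(V_i,V)$ have no higher cohomology, and the restrictions are onto on $H^0$. The cellular cochain complex of $\End V$ is the inverse limit of this tower. Milnor's exact sequence now gives $H^j(K;\End V)=0$ for $j>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:operations}]
The degree of $m_{k,\beta}$ follows from (K1). Integration of forms twisted by $|T_{\ev_0}|$ is an even map, as is $\Phi$, while $\iota$ is odd. So $m_{k,\beta}$ is odd. For $\beta=0$ the integrand is pulled back from $[0,1]\times K$. This gives the product for $k=2$ and zero for $k\geq3$.

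To obtain the $A_\infty$ relations, apply Stokes' formula to~\eqref{E:def}. The interior terms are those involving $m_{1,0}$. Consider a boundary face on which $u''$ is attached to $u'$, and let $\nu$ be the orientation line of its normal direction. On this face,
$$|T_{\ev_0}|\cong\nu\otimes|T_{\ev_0'}|\otimes|T_{\ev_0''}|.$$
Substitute~\eqref{E:or} for all three spaces. The resulting identification is~\eqref{E:glue}, together with the cancellation of $\nu$ and the factor $\tau$ of the node against the factor $|\fa|^{-1}$ of $u''$.

This cancellation is the same on every face. Indeed, changing the gluing parameter and moving the node act on $u''$ by the dilation and the translation that span $\fa$. By (K3) and the composition rule for $\Phi$, the face therefore contributes $m_{k',\beta'}(\dots,m_{k'',\beta''}(\dots),\dots)$ with its Koszul sign, times one universal sign. Replacing $\iota$ by $-\iota$ changes the sign of the interior terms but not of these composites. So one choice of $\iota$ gives (A1).

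Property (A2) holds because integration commutes with restriction to $\lambda=i$, where the moduli space is empty unless $\beta\in G_i$. By Theorem~\ref{T:path}, each fibre of $\ev_0$ on $\cM_1(\delta)$ over $\lambda=0$ is a single regular disc $u$. The value of $m^0_{0,\delta}$ at the corresponding point is then $\pm\Phi_u\neq0$, which is (A3). For small perturbations, the values of $m^0_{k,\beta}$ are supported in a prescribed neighbourhood of the compact image of $\ev_0$. Only finitely many pairs $(k,\beta)$ are involved, so (A4) follows.

Now consider the system (C1). A flat section is a finite combination of the $\be_g$, since its rows are finite. The product is matrix multiplication. We take $\be_1$ to be the identity matrix, defined by the trivial caps. This gives (U1).

Let $\cA_\beta$ consist of the matrices whose $(p,gp)$ entries vanish for $g\notin P(\beta)$. It is a direct summand of $\cA$. The sets $P(\beta)$ are invariant under conjugation, and $P(\beta)P(\beta')\subset P(\beta+\beta')$. In the definition of $\Phi_u$, write $q_i=g_ip_i$. Then $g_0=g_k\cdots g_1h$, where $hp_0$ is the end of the continuous lift of $\partial u$ that starts at $p_0$. Since $h\in P([u])$, we obtain (U2).

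Property (U3) is obtained algebraically; compare \cite[Lemma~2.1]{Se}. Regard $m_{*,\beta}=(m_{k,\beta})_k$ as a Hochschild cochain of the unital differential graded algebra $C$. The Hochschild differential is $\partial=[m_{*,0},\,\cdot\,]$, where the bracket is Gerstenhaber's. Call a cochain \emph{normalized} if it vanishes whenever an argument is $\be$. Normalized cochains are closed under the bracket.

The normalization theorem for cosimplicial modules provides a homotopy $\sigma$, built from products and insertions of $\be$. It vanishes on normalized cochains, and $1-\partial\sigma-\sigma\partial$ takes values in them; see \cite[Sections~1.5 and~1.6]{Lo}.

Treat the non-zero classes $\beta$ in order of area, and suppose that $m_{*,\gamma}$ is normalized for all earlier $\gamma\neq0$. The $A_\infty$ relations express $\partial m_{*,\beta}$ through brackets of these cochains, so it is normalized. Hence $m_{*,\beta}-\partial\sigma m_{*,\beta}$ is normalized. Replace the whole structure $m$ by
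$$\exp\big(\operatorname{ad}(T^\beta\sigma m_{*,\beta})\big)\,m.$$
This is again an $A_\infty$ structure. Its earlier terms are unchanged, and its term of class $\beta$ is $m_{*,\beta}-\partial\sigma m_{*,\beta}$. There are finitely many steps, and each lowers the available bound on $k$ by a bounded amount. So it suffices to start with a large bound.

Each new operation is a combination of composites of old ones, of the same total class and degree, with copies of $\be$ inserted. So (A1), (A2) and (U2) persist. By (G2), the class $\delta$ is not a sum of two non-zero elements of $G_0$. Hence $m^0_{0,\delta}$ changes only by an exact form of degree $0$, which is zero. Thus (A3) persists too.
\end{proof}

\section{Basic notions and conventions}\label{S:basic}

\subsection{Tame symplectic manifolds}
An almost complex structure $J$ is \emph{compatible} with $\omega$ if $\omega(\cdot,J\cdot)$ is a Riemannian metric. It is \emph{geometrically bounded} if this metric is complete, with sectional curvature bounded above and injectivity radius bounded away from zero. We call $(M,\omega)$ \emph{tame} if it admits such a structure~\cite{ALP}. A product of tame manifolds is tame.

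\subsection{The Maslov class and the area class}
For a map $u$ of a compact oriented surface to $(M,L)$, the area is $\int u^*\omega$, and $\mu(u)$ is the Maslov index of the pair $(u^*TM,u^*TL)$. Both define homomorphisms on $H_2(M,L)=H_2(M,L;\Z)$. The unit disc in $\CC$ has index $2$. In general $\mu(\beta)\equiv w_1(L)(\partial\beta)$ modulo $2$.

\subsection{Displacement energy}
For a compactly supported function $H$ on $[0,1]\times M$ we put $\omega(X_{H_t},\cdot)=-dH_t$ and $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$. The Lagrangian $L$ is \emph{displaceable} if the time-one map of some $H$ moves it off itself. The number $e(L)$ is the infimum of $\|H\|$ over all such $H$.

\subsection{Stable discs}
A stable $J$-holomorphic disc is a stable map from a connected tree of discs and spheres, with one boundary component, which is mapped to $L$, and with at least one boundary marked point. Constant components are allowed. Stable discs of bounded area stay in a compact subset of $M$. By Gromov compactness they represent finitely many classes, and the non-constant ones have area bounded away from zero. Hence only finitely many effective classes have area below a given bound.

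\end{document}
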